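\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fs}{\mathfrak s}
\newcommand{\kk}{\langle k\rangle}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ls}{\lesssim}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\DeclareMathOperator{\mdiv}{div}

\begin{document}

\title[Navier-Stokes equations with Dirichlet white noise]{Global well-posedness of the 2D Navier-Stokes equations with white noise in the no-slip boundary condition}
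\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove global-in-time pathwise well-posedness for the Navier-Stokes equations in the half-plane above a rigid wall whose tangential velocity is a white noise in time. The initial velocity is an arbitrary solenoidal field in $H^1_0$, and the noise intensity is below an absolute constant. The noise is scaling critical, the solution has infinite energy, and the local Reynolds number of its boundary layer is unbounded for every positive intensity.
We lift the wall velocity to a solution of the linear stochastic problem and solve for the remainder. The a priori bound for the remainder combines a saturation of the energy production in each space-time box with a quantitative propagation of local smallness and the independence of Brownian increments.

Global well-posedness with Dirichlet boundary noise was previously known for fractional noise with Hurst parameter above $3/4$.
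\end{abstract}

\maketitle

\section{Introduction}

This paper shows that a two-dimensional viscous fluid develops no singularity when the wall bounding it performs a Brownian motion of small diffusivity. The main result is global existence and uniqueness for initial data of any size. The main difficulty is that the noise is invariant under the Navier-Stokes scaling. It creates a boundary layer at every small scale, and at every scale this layer violates the energy stability criterion during a positive fraction of the time. We show that the flow cannot exploit these rare events, because it cannot anticipate them.

Evolution equations with boundary noise were introduced by Da Prato and Zabczyk \cite{DPZ}. For Dirichlet white noise, even the solution of the heat equation fails to be square integrable. The subsequent theory treats linear or Lipschitz problems in weighted spaces; see Al\`os and Bonaccorsi \cite{AB} and Goldys and Peszat \cite{GP}.

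For the Navier-Stokes equations, Agresti and Luongo \cite{AL} proved global well-posedness in two dimensions when the white noise prescribes the boundary \emph{stress}. That problem is subcritical and its solutions have finite energy. For a random boundary \emph{velocity}, the best result we know is due to Agresti, Blessing and Luongo \cite{ABL}. They obtain global well-posedness in a channel for fractional noise with Hurst parameter $\mathcal H>3/4$, and describe this as partially closing the gap between the two boundary conditions. White noise corresponds to $\mathcal H=1/2$. Fan, Jolly and Pakzad \cite{FJP} studied shear flow driven by a rigid wall with an Ornstein-Uhlenbeck velocity, and Del Sarto and Lenzi \cite{DSL} considered Dirichlet noise acting on a temperature. Global results for singular noise in the bulk \cite{DPD,HR} rely on structures that a no-slip wall does not offer.

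We now describe the problem. Write $z=(x,y)\in\R^2_+=\R\times(0,\infty)$. Let $B$ be a standard Brownian motion with augmented filtration $(\mathfrak F_t)$, and let $W=\sigma B$ be the displacement of the wall. With unit viscosity, the equations are
\begin{equation}\label{eq:NS}
\left\{\begin{aligned}
\del_tu+(u\cdot\nabla)u-\Delta u+\nabla p&=0,\quad \mdiv u=0&&\text{in }(0,\infty)\times\R^2_+,\\
u(t,x,0)=\dot W(t)\,e_1,\qquad u(0)&=v_0 .
\end{aligned}\right.
\end{equation}
The Stokes problem with this boundary value and zero initial value is solved by $\theta e_1$, where
\begin{equation}\label{eq:theta}
\theta(t,y)=\int_0^t P(t-s,y)\dd W(s),\qquad P(s,y)=\frac{y\,e^{-y^2/4s}}{2\sqrt\pi\,s^{3/2}} .
\end{equation}
The function $\theta$ is smooth for $y>0$, and $\theta(\cdot,y)\to\dot W$ in distributions as $y\to0$. We call $u=\theta e_1+v$ a solution of \eqref{eq:NS} if $v$ is solenoidal, vanishes on the wall, and solves
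\begin{equation}\label{eq:v}
\del_tv-\Delta v+Kv+\mdiv(v\otimes v)+\nabla p=0,\quad v(0)=v_0,\qquad Kv\coloneqq\theta\,\del_xv+v_2\,\del_y\theta\,e_1 .
\end{equation}
The energy identity for $v$ is
\begin{equation}\label{eq:energy}
\frac12\frac{\mathrm d}{\mathrm dt}\|v\|^2+\|\nabla v\|^2=-\int\del_y\theta\,v_1v_2\dd z .
\end{equation}
Hopf's classical argument \cite{Hopf} absorbs the right-hand side if $y^2\del_y\theta$ is small near the wall. But as $y\to0$, the variance of $y^2\del_y\theta(t,y)$ tends to a positive multiple of $\sigma^2$. This function of $y$ is almost surely unbounded, however small $\sigma>0$ is.

Here is the main result in brief. The precise statement is Theorem~\ref{thm:main}.

\begin{thm}
There is an absolute constant $\sigma_0>0$ such that, for $\sigma\le\sigma_0$ and every solenoidal $v_0\in H^1_0(\R^2_+)^2$, problem \eqref{eq:NS} has almost surely a unique global solution. It is the limit of the solutions driven by mollified noise.
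\end{thm}

As far as we know, this is the first global well-posedness theorem for the Navier-Stokes equations with Dirichlet white noise. The threshold depends neither on $v_0$ nor on the time horizon. For viscosity $\nu$ it reads $\sigma^2\le\sigma_0^2\nu$. The theorem does not contain that of \cite{ABL}, where the noise may depend on $x$ and the domain is a channel.

The architecture is taken from Brandt, Hieber and Roy \cite{BHR}, who treat a stochastically forced fluid coupled to a damped plate. They lift the boundary velocity by a Stokes solution, simplify the linear operator by a similarity transform, split off the linear stochastic problem, and exclude blow-up of the remainder by a priori estimates. Such splittings are classical; see \cite{DPZ,DPD}. Our similarity transform is that of Ukai \cite{Ukai}. In \cite{BHR} the stochastic part is regular enough for Gronwall's lemma. Here that step is replaced by three observations.

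First, the energy produced in a parabolic Whitney box can be computed from the momentum equation. It is therefore only linear in $v$ when $v$ is large, and each box gains at most a bounded amount over its dissipation. Second, $v$ cannot be large in a box unless it was present nearby at an earlier time or much energy is dissipated on the way. Third, the earlier state is independent of the noise that makes the box unstable. The second step is related to local-in-space smoothing \cite{JS,ABP}, and it uses shrinking regions as in \cite{Tao}. We need a version up to the wall, in the presence of $\theta$, with polynomial constants.

Section~\ref{sec:prelim} collects tools. Section~\ref{sec:op} treats the linearized operator and Section~\ref{sec:stoch} the linear stochastic problem. Local well-posedness is proved in Section~\ref{sec:loc} and global well-posedness in Section~\ref{sec:glob}. Section~\ref{sec:further} contains the approximation result and open questions.

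\section{Preliminaries}\label{sec:prelim}

We fix $\delta=10^{-3}$ and $\eta=10^{-6}$. Constants implicit in $\ls$ are absolute. We write $\|\cdot\|$ for spatial $L^2$-norms, $\hat y=\min(y,1)$ and $\nabla^\perp=(\del_y,-\del_x)$, and we identify $x'\in\R$ with $(x',0)$. Balls $B_\rho$ are intersected with the closed half-plane. The smooth function $0\le\chi\le1$ equals $1$ on $[0,\frac12]$ and $0$ on $[1,\infty)$. For functions of time we put $|g|_p=\|g\|_{L^p(0,T)}$, and $\|g\|_{\infty,p}$ is the supremum of $|g|_p$ over the space variables. Unless stated otherwise, $T\le1$. \emph{Rescaling by $h$} means passing to $hv(h^2t,hz)$ and $h\theta(h^2t,hy)$, possibly after a translation in $t$ and $x$. This preserves \eqref{eq:v}.

Let $H$ and $V$ be the usual solenoidal subspaces of $L^2$ and $H^1_0$. Let $H_k$ and $V_k$ be their fibres at the frequency $k\ne0$ dual to $x$. On a fibre $\nabla=(ik,\del_y)$, and $H^1_0(\R_+)$ carries the norm $\|\del_yw\|+\kk\|w\|$, where $\kk=(1+k^2)^{1/2}$. Put
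\[
\mathcal E_k=L^\infty_tL^2_y\cap L^2_tH^1_0,\qquad \mathcal E_k'=L^1_tL^2_y+L^2_tH^{-1}.
\]
The inequalities $|w(y)|^2\le y\|\del_yw\|^2$ and $|w(y)|^2\le2\|w\|\|\del_yw\|$ give, for $2\le p\le4$,
\begin{equation}\label{eq:interp}
\begin{gathered}
|w(y)|_2\ls\min(y,\kk^{-1})^{1/2}\|w\|_{L^2_tH^1_0},\\
\|w\|_{L^p_tL^\infty_y}\ls\kk^{\frac12-\frac2p}\|w\|_{\mathcal E_k},\qquad
\|w\|_{L^4_tL^4_y}\ls\kk^{-\frac14}\|w\|_{\mathcal E_k}.
\end{gathered}
\end{equation}

Ukai's transform conjugates the Stokes operator to the Dirichlet Laplacian. It is
\[
U_k\zeta=(\psi',-ik\psi)=\zeta e_1-(|k|,ik)\psi,\qquad\psi(y)=\int_0^ye^{-|k|(y-y')}\zeta(y')\dd y' .
\]

\begin{lem}\label{lem:Ukai}
$U_k\colon L^2(\R_+)\to H_k$ is unitary, maps $H^1_0$ onto $V_k$, and satisfies $\|\nabla U_k\zeta\|=\|\nabla\zeta\|$. For $y\le2$, $j\le2$ and $\zeta$ with values in any Banach space,
\[
|\del_k^jU_k\zeta(y)|\ls\kk^{-j}\sup_{(0,y]}|\zeta|,\qquad|(\del_k^jU_k\zeta)_2(y)|\ls\kk^{1-j}\,y\sup_{(0,y]}|\zeta| .
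\]
The adjoint $U_k^*$ commutes with $\del_y$ and preserves support in $[0,1]$. On functions with such support, $\del_k^jU_k^*$ has norm $\ls\kk^{-j}$ in $L^2_y$ and $L^\infty_y$.
\end{lem}

\begin{proof}
We have $\zeta=\psi'+|k|\psi$, and $\|\psi'+|k|\psi\|^2=\|\psi'\|^2+k^2\|\psi\|^2$ because $\psi(0)=0$. If $\zeta(0)=0$, the same identity applies to $\psi'$. The other claims are read off from the kernel $|k|e^{-|k|s}$ for $0\le s\le2$.
\end{proof}

We use two standard kernel bounds. Let $m(k)$ be an operator-valued symbol that is continuous at $0$ and satisfies $\|\del_k^jm\|\le\kk^{-s-j}$ for $j\le2$ and $k\ne0$, where $0<s<1$. Splitting at $|k|=1/|x|$ and integrating by parts gives
\begin{equation}\label{eq:mult}
\|\check m(x)\|\le C_s\min(|x|^{s-1},|x|^{-2}).
\end{equation}
Next, if $\mathbb P$ is the Leray projection on $\R^2$, the Oseen kernel $O$ of $e^{t\Delta}\mathbb P$ satisfies (see \cite{LR})
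\begin{equation}\label{eq:Oseen}
|\nabla^jO(t,z)|\ls(|z|+\sqrt t)^{-2-j}.
\end{equation}

Dissipation will be measured by the density $\fe=|\nabla v|^2+|v|^2/y^2$. Hardy's inequality gives $\int\fe\ls\|\nabla v\|^2$. We localize it with
\[
\varpi(z)=\frac{y^\eta}{(1+|z|)^{1+\eta}},\qquad\varpi_0(z)=\frac{y^\eta}{(1+|z|)^{1+2\eta}},\qquad q(s)=\min(s^2,\sqrt s).
\]
For $g\ge0$ and $h\in2^\Z$ put
\[
\fs_h(g)=\sum_{x_0\in h\Z}\Bigl[\int g\,\varpi_0\Bigl(\frac{z-x_0}h\Bigr)\dd z+q\Bigl(\int g\,\varpi\Bigl(\frac{z-x_0}h\Bigr)\dd z\Bigr)\Bigr].
\]
This functional is monotone, and $\fs_h(g+g')\ls\fs_h(g)+\fs_h(g')$. It can be summed over all scales.

\begin{lem}\label{lem:sum}
\begin{enumerate}[(a)]
\item $\sum_hh^{-2}\fs_h(h^2g)\ls\int g$.
\item Let $g=g(t,z)\ge0$, and let $\mathcal I_h$ be partitions of the time axis such that $\mathcal I_h$ refines $\mathcal I_{2h}$. Then $\sum_h\sum_{I\in\mathcal I_h}\fs_h(\int_Ig\dd t)\ls\iint g$.
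\end{enumerate}
\end{lem}

\begin{proof}
We prove (b). The sum over $x_0$ of $(\varpi_0+\varpi1_{y\le1})((z-x_0)/h)$ is $\ls\min(y/h,h/y)^\eta$, which is summable in $h$. Since $q(s)\le s$, only $\varpi1_{y>1}$ remains. Put
\[
\pi(t,x)=\int g(t,z')\,y'^\eta|z'-x|^{-1-\eta}\dd z',\qquad p_I(x)=\int_I\pi(t,x)\dd t .
\]
Then $\iint\pi\ls\iint g$. The remaining argument of $q$ is $\ls hp_I(x)$ for every $x$ with $|x-x_0|\le h$. If $I_h(t)\in\mathcal I_h$ contains $t$, the remaining sum is therefore
\[
\ls\sum_{h,I}h^{-1}\int q(hp_I)\dd x=\iint\pi\sum_h\min(s_h,s_h^{-1/2}),\qquad s_h=hp_{I_h(t)}(x).
\]
The inner sum is bounded because $s_{2h}\ge2s_h$. For (a), use $s_h=h^3\pi(x)$.
\end{proof}

\section{The linearized operator around a singular shear flow}\label{sec:op}

This section is deterministic. Let $\theta$ and $\del_y\theta$ be continuous for $y>0$, and set
\[
\gamma_k[\theta](t)=\sup\bigl\{2\|\theta(t)w_2\|^2-\tfrac12\|\nabla w\|^2:\ w\in V_k,\ \|w\|=1\bigr\}.
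\]
For $\Lambda\ge1$, we call $\theta$ \emph{$\Lambda$-admissible} on an interval if on that interval
\begin{equation}\label{eq:adm}
|\theta|+y|\del_y\theta|\le\Lambda\,\frac{y^\delta+y^{-\delta}}y,\qquad\int_s^t\gamma_k[\theta]\le\delta\log(2+|k|)+\log\Lambda
\end{equation}
for all $s<t$ and $k\neq0$. Rescaling by $h$ turns a $\Lambda$-admissible function into a $\Lambda\max(h,h^{-1})^\delta$-admissible one. In this section, $\theta$ is $\Lambda$-admissible on $(0,T)$.

Let $K_k$ be the fibre of $K$. Incompressibility gives $|w_2(y)|_2\le|k|y\sup_{(0,y]}|w|_2$. Moreover,
\begin{equation}\label{eq:int}
\int_0^1y^{-1-\delta}\min(y,\kk^{-1})^{1/2}\dd y\ls\kk^{\delta-1/2}.
\end{equation}
Using these facts and \eqref{eq:interp} for $y\le1$, and Hardy's inequality for $y\ge1$, we get
\begin{equation}\label{eq:K}
\|K_kw\|_{L^2_tH^{-1}}\ls\Lambda\kk^\delta\|\nabla w\|_{L^2_tL^2_y},\qquad w\in L^2_tV_k .
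\end{equation}

\begin{prop}\label{prop:mode}
For $w_0\in H_k$ and $f\in\mathcal E_k'$, the no-slip problem $\del_tw-\Delta w+K_kw+\nabla p=f$, $w(0)=w_0$, has a unique solenoidal solution $w\in\mathcal E_k$, and
\[
\|w\|_{\mathcal E_k}\ls\Lambda\kk^\delta\bigl(\|w_0\|+\|f\|_{\mathcal E'_k}\bigr).
\]
\end{prop}

\begin{proof}
For fixed $k$, the form of $K_k$ is of lower order and $\gamma_k$ is bounded. Lions' theorem gives existence and uniqueness. Since $\del_yw_2\,\bar w_1=-ik|w_1|^2$, integration by parts yields $\operatorname{Re}\langle K_kw,w\rangle=-\operatorname{Re}\int\theta w_2\del_y\bar w_1$. Hence
\[
\tfrac{\mathrm d}{\mathrm dt}\|w\|^2+\|\nabla w\|^2\le\gamma_k\|w\|^2+2\operatorname{Re}\langle f,w\rangle .
\]
The Lipschitz function $\omega(t)=\sup_{s\le t}\int_s^t\gamma_k$ satisfies $\omega'\ge\gamma_k$ and $1\le e^\omega\le\Lambda(2+|k|)^\delta$. Multiply by $e^{-\omega}$ and integrate.
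\end{proof}

Let $\cG f$ denote the solution on $\R^2_+$ with force $f$ and zero initial value. To localize in space, split
\[
\theta^\flat=\chi(8y)\theta,\qquad\theta^\sharp=\theta-\theta^\flat,\qquad\text{so that}\quad|\theta^\sharp|+|\del_y\theta^\sharp|\ls\Lambda1_{y\ge1/16}.
\]
Then $\theta^\flat$ is $C\Lambda$-admissible. We write $K^\flat$ and $\cG^\flat$ for its operators, and first treat forces near the wall. Put
\[
\mathsf k(z,x')=(1+|z-x'|)^{-2}+1_{\{y\le2,\ |x-x'|\le1\}}|x-x'|^{-19/20}.
\]

\begin{lem}\label{lem:wall}
Let the force $f$, the initial value $w_0$ and the tensor $F$ be supported in $y\le1$. The solution $w$ of the linear problem with $K^\flat$ and data $(f,w_0)$ satisfies
\[
|w(z)|_{7/2}\ls\Lambda^7\int\mathsf k(z,x')\bigl(\|f(x')\|_{L^1_tL^2_y}+\|w_0(x')\|_{L^2_y}\bigr)\dd x' .
\]
Moreover, $\|\cG^\flat\mdiv F\|_{\infty,3}\ls\Lambda^7\|F\|_{\infty,3/2}$.
\end{lem}

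\begin{proof}
Write $w_k=U_k\zeta$. Then
\[
(\del_t+k^2-\del_y^2+M_k)\zeta=U_k^*f_k,\qquad\zeta|_{y=0}=0,\qquad M_k=U_k^*K^\flat_kU_k .
\]
The range of $M_k$ is supported in $[0,1]$. Lemma~\ref{lem:Ukai}, \eqref{eq:interp} and \eqref{eq:int} give, for $j\le2$,
\begin{equation}\label{eq:M}
\|\del_k^jM_k\zeta\|_{\mathcal E'_k}\ls\Lambda\kk^{\frac12+\delta-j}\|\zeta\|_{\infty,2}\ls\Lambda\kk^{\delta-j}\|\zeta\|_{\mathcal E_k}.
\end{equation}
By Proposition~\ref{prop:mode}, the solution operator $\cR_k$ of the equation for $\zeta$ has norm $\ls\Lambda\kk^\delta$. The resolvent identity gives $\|\del_k^j\cR_k\|\ls\Lambda^5\kk^{5\delta-j}$. All these operators are continuous at $k=0$. For $y\le2$, the first claim now follows from \eqref{eq:interp} with $p=7/2$ and \eqref{eq:mult}, since $\frac1{14}-5\delta>\frac1{20}$.

Let $y\ge2$. The function $\zeta$ solves a Dirichlet heat equation whose source and initial value are supported in $[0,1]$. The Gaussian bounds therefore give $|\del^j_k\zeta(y')|_{7/2}\ls\Lambda^7e^{-y'}\kk^{-10}$ for $y'\ge3/2$ and data of norm one. For $y'\le3/2$ we use the bound on $\cR_k$ and the factor $e^{-|k|(y-y')}$ in $U_k$. The symbol $m(k)$ mapping the data to $w_k(\cdot,y)\in L^{7/2}_t$ thus satisfies
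\[
\int\|m\|\dd k\ls\Lambda^7y^{-2},\qquad\|m'(0\pm)\|+\int_{k\ne0}\|m''\|\dd k\ls\Lambda^7 .
\]
Its kernel is $\ls\Lambda^7\min(y^{-2},|x-x'|^{-2})$, as required.

For the second claim, write $U_k^*(\mdiv F)_k=\del_yF'+\kk F''$ using Lemma~\ref{lem:Ukai}. Let $\zeta^0$ solve the Dirichlet heat equation with this source. The kernels acting on $F'$ and $F''$, differentiated $j$ times in $k$, are
\[
\ls\kk^{-j}t^{-1}\exp\bigl(-c|y-y'|^2/t-c\kk^2t\bigr).
\]
Their $L^1_yL^r_t$-norm is $\ls\kk^{1-2/r-j}$ for $r=\frac32$ and $r=\frac65$. By Young's inequality, $F\mapsto\zeta^0$ gains $\kk^{-1/3}$ into $\|\cdot\|_{\infty,3}$ and $\kk^{-2/3}$ into $\|\cdot\|_{\infty,2}$. We have $\zeta=\zeta^0-\cR_kM_k\zeta^0$. By \eqref{eq:M} and \eqref{eq:interp} with $p=3$, the $j$-th derivative of the full symbol is $\ls\Lambda^6\kk^{-1/3+6\delta-j}$ for $y\le2$. Its kernel is integrable by \eqref{eq:mult}. The case $y\ge2$ is treated as before.
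\end{proof}

We turn to general forces. Let $D_R=[-R,R]\times(0,R]$, and let $\Gamma_R$ be its boundary in $\R^2_+$. Let $\phi_r$ be a standard mollifier of radius $r$. For a tensor $F$, define the measure
\[
\mathrm d\nu_F=\frac{|F(z')|_1}{(1+y')^2}\dd z'+\bigl\||F(x')|+|\nabla F(x')|\bigr\|_{L^1_tL^2_y(0,1)}\dd x',
\]
whose second part is carried by the wall, and put
\[
\cN_r(z)=\int\frac{|F(z')|_1\dd z'}{(r+|z-z'|)^3}+\int\frac{\mathrm d\nu_F(z')}{(r+|z-z'|)^2}.
\]

\begin{prop}\label{prop:Green}
\begin{enumerate}[(a)]
\item $\|\cG^\flat\mdiv F\|_{\infty,3}\ls\Lambda^7\|F\|_{\infty,3/2}$.
\item If $R,\ell\ge2$, $z\in D_R$, and $f$ vanishes outside $D_{R+2\ell}\setminus D_R$, then
\[
|\cG^\flat f(z)|_{7/2}\ls\Lambda^7\ell\int_R^{R+2\ell}(r-R)^{-19/20}\|f\|_{L^1_tL^2(\Gamma_r)}\dd r .
\]
\item Let $r\ge4$. If $F=0$ on $B_r(z)$, then $|\cG^\flat\mdiv F(z)|_3\ls\Lambda^7\cN_r(z)$. If $y\ge2r$, then $|\phi_r*\cG^\flat\mdiv F(z)|_3\ls\Lambda^7\cN_r(z)$ with no condition on the support.
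\item Let $v^0$ solve the unforced problem with $K^\flat$ and initial value $v_0\in V$. Let $\fe(0)$ be the density of $v_0$, and put $a=\int\fe(0)\varpi$ and $a_0=\int\fe(0)\varpi_0$. Then
\[
|v^0(z)|_3\ls\Lambda^7(1+|z|)^2\sqrt{a_0},\qquad\int|v^0(z)|_2^2\,(1+|z|)^{-3}\dd z\ls\Lambda^{14}a .
\]
\end{enumerate}
\end{prop}

\begin{proof}
Split $f$, $F$ and the stream function of $v_0$ using $\chi(y)$. Lemma~\ref{lem:wall} applies to the parts near the wall. Reflect the other parts across the wall, evenly in the first component and oddly in the second. Let $w=\nabla^\perp\psi$, with $\psi$ odd in $y$, be the corresponding Stokes flow in $\R^2$. Put
\[
\tilde w=\nabla^\perp(\chi(4y)\psi),\qquad g=(\del_t-\Delta)\tilde w .
\]
The field $w-\tilde w$ vanishes for $y\le\frac18$, so $K^\flat$ annihilates it. The solution with these data is therefore
\begin{equation}\label{eq:param}
w-\tilde w+\cG^\flat g .
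\end{equation}
The data of $w$ are at distance at least $\frac14$ from the supports of $\tilde w$ and $g$. By \eqref{eq:Oseen}, $\sup_y(|\tilde w(x,y)|_\infty+|g(x,y)|_1)$ is bounded by a multiple of
\begin{equation}\label{eq:res}
\int\frac{|f(z')|_1\dd z'}{(1+|x-z'|)^2},\qquad\int\frac{|F(z')|_1\dd z'}{(1+|x-z'|)^3},\qquad\text{or}\qquad\int e^{-|x-z'|}|v_0(z')|\dd z',
\end{equation}
according to the type of data. We estimate $\cG^\flat g$ by Lemma~\ref{lem:wall}.

For (a), it remains to note that $|\nabla O(z)|_{3/2}\ls\min(|z|^{-5/3},|z|^{-3})$ is integrable.

For (b), we have $|O(z)|_{7/2}\ls\min(|z|^{-10/7},|z|^{-2})$. The $L^2$-norm of this function on a line at distance $d$ from the origin is $\ls d^{-19/20}$. Apply the Cauchy-Schwarz inequality on each $\Gamma_r$, here and in \eqref{eq:res}.

For (c), use \eqref{eq:Oseen} and $|\phi_r*\nabla O|\ls(r+|z|)^{-3}$ to bound $w$. For $\cG^\flat g$, use
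\[
\int\frac{\mathsf k(z,x'')\dd x''}{(1+|x''-z'|)^3}\ls d^{-3}+d^{-2}(1+y')^{-2},\qquad d=1+y+|z-z'| .
\]
This holds because one of $1+|z-x''|$ and $1+|x''-z'|$ is at least a multiple of $d$.

For (d), put $G(x)^2=\int e^{-|x-z'|}\fe(0)\hat y'^\eta\dd z'$. This function is comparable to a constant on each unit interval, and $\int G^2(1+|x|)^{-1-2\eta}\ls a_0$. The Sobolev inequality in $x$ gives
\[
\|v_0(x)\|^2_{L^2_y(0,1)}\ls\int_{|x'-x|<1,\,y'<1}\bigl(|v_0|^2+|v_0||\del_xv_0|\bigr)\ls G(x)^2 .
\]
The last expression in \eqref{eq:res} is also $\ls G(x)$. By Cauchy-Schwarz,
\[
|(v^0-w)(z)|_3\ls\Lambda^7\sqrt{a_0}\,(1+|z|)^{2/3}(1+y)^{-1},
\]
which is consistent with both claims since $a_0\le a$. Finally, $w$ is a heat flow. The $L^3_t$-norm of the heat kernel is $\ls|z|^{-4/3}e^{-|z|}$, so the embedding $H^1\subset L^4$ on unit squares gives the first claim. The heat flow is bounded in $L^2((1+|z|)^{-3}\mathrm dz)$ and $y^2(1+|z|)^{-3}\le\varpi$, which gives the second.
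\end{proof}

\section{The linear stochastic problem}\label{sec:stoch}

We now show that \eqref{eq:theta} is admissible, and we record which increments of $W$ determine the constant. Extend $W$ and $\theta$ by zero to $t<0$. For an interval $I$, let $\theta^I$ be given by \eqref{eq:theta} with the integration restricted to $I$. If $|I|=4\rho^2$, define
\[
\Xi(I)=\sup_{k\ne0}\ \sup_{s<t\text{ in }I}\Bigl(\int_s^t\gamma_k[2\theta^I]-\delta\log(2+\rho|k|)\Bigr).
\]

\begin{lem}\label{lem:conc}
If $\sigma$ is small, then $\bP(\Xi(I)>b)\ls e^{-cb/\sigma^2}$ for all $b\ge1$.
\end{lem}

\begin{proof}
By scaling, take $\rho=1$, and write $\theta$ for $\theta^I$. For dyadic $N\ge1$ put
\[
R_N(t)=\sup_{y\ge1/N}|\theta|+N\Bigl(\int_0^{1/N}\Bigl(|\theta|-\frac1{12Ny^2}\Bigr)_+^2y\dd y\Bigr)^{1/2}.
\]
Let $N$ be the least such number with $N\ge|k|$. For $w\in V_k$ we have $|w_2(y)|^2\le N^2y\|w\|^2$, and Hardy's inequality gives $\|w_2/y^2\|\le\frac43N\|\del_yw_1\|$. Hence $\|\theta w_2\|\le\frac19\|\nabla w\|+R_N\|w\|$, and
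\begin{equation}\label{eq:gamma}
\gamma_k[2\theta]\le16R_N^2-k^2/4 .
\end{equation}

The Gaussian variable $\del_y^l\theta(t,y)$ has standard deviation $\ls\sigma y^{-1-l}$. We have $\sup_{y\ge1/N}|\theta|\le\int_{1/N}^\infty|\del_y\theta|$, and $(s-s')_+^2\le s^4/s'^2$ for $s,s'>0$. These give $\E R_N(t)^2\ls\sigma^2N^2$.

Shifting $B$ by $\int_0^\cdot g$ changes $\sup_y|\theta(t,y)|$, and hence $R_N(t)$, by at most $C\sigma$ times the Hardy-Littlewood maximal function of $g$ at $t$. Indeed, $P(s,y)=y^{-2}P(s/y^2,1)$ and $P(s,1)\ls(1+s)^{-3/2}$. Thus $\|R_N\|_{L^2(I')}$ is $C\sigma$-Lipschitz in Cameron-Martin directions for each interval $I'$. The Gaussian concentration inequality \cite[Ch.~4]{Bog} yields
\[
\bP\Bigl(16\int_{I'}R_N^2>C\sigma^2N^2|I'|+\delta\log N+\tfrac b2\Bigr)\ls N^{-c/\sigma^2}e^{-cb/\sigma^2}.
\]
Sum this over $N$ and over the $O(N^4)$ intervals $I'$ with endpoints on a grid of mesh $N^{-2}$ in $I$. Every subinterval of $I$ lies in one of these that is longer by at most $2N^{-2}$. Since $k^2\ge N^2/4$ for $N\ge2$, the claim follows from \eqref{eq:gamma} when $\sigma$ is small.
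\end{proof}

A \emph{window} of scale $r\in\{1,\frac12,\frac14,\dots\}$ is an interval $J=(t_J-2r^2,t_J)$ with $t_J\in r^2\Z$ that meets $[0,1]$. For $j\ge0$ put
\[
\rho_j=2^jr,\qquad I_j=[t_J-4\rho_j^2,t_J],\qquad A_0=I_0,\qquad A_j=I_j\setminus I_{j-1}\quad(j\ge1).
\]
Let $b_j=\rho_j^{-\delta}[W]_{C^{(1-\delta)/2}(A_j)}$. For a parameter $\eps\in(0,1)$, to be fixed in Lemma~\ref{lem:prod}, define
\[
\Omega_m(J)=\Bigl\{\sum_{j\le m}b_j^2>\eps^2(m+1)\Bigr\}\cup\{\Xi(I_m)>m+1\},\qquad m\ge0 .
\]
Let $m(J)$ be the largest $m$ for which $\Omega_m(J)$ occurs, and let $m(J)=-1$ if there is none. The interval immediately preceding $I_m$ is
\[
S_m(J)=[t_J-8\rho_m^2,\ t_J-4\rho_m^2].
\]

\begin{prop}\label{prop:noise}
There are an absolute constant $C_1$, which is a power of $2$, and $\vartheta=\vartheta(\sigma,\eps)$, which tends to $0$ as $\sigma\to0$, with the following properties.
\begin{enumerate}[(a)]
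\item $\bP(\Omega_m(J))\le\vartheta^{m+1}$, and $\Omega_m(J)$ is independent of $\mathfrak F_{\max(s,0)}$ for $s\in S_m(J)$. In particular, $m(J)<\infty$ almost surely if $\vartheta<1$.
\item With $m=m(J)$, for $t\in J$, $y\ge r/2$, $l\le2$ and $j\ge0$,
\[
y^{1+l}|\del_y^l\theta|\ls\eps\bigl(m+2+\log_+(y/r)\bigr),\qquad\int_r^{\rho_j}|\theta|\dd y\ls\eps(m+2+j).
\]
\item Let $m\ge\max(m(J),0)$. After rescaling by $\rho_{m+2}$, the interval $S_m(J)\cup I_m$ has length $\frac12$, and $\theta$ is $\Lambda_m$-admissible on it, where $\Lambda_m=C_1^{m+1}$.
\end{enumerate}
\end{prop}

\begin{proof}
The $b_j$ are independent, and $\E\exp(cb_j^2/\sigma^2)\le2$ by Fernique's theorem and scaling. Together with Lemma~\ref{lem:conc}, this bounds the probability in (a). The event involves only increments in $I_m$.

Let $W^j$ be the path with the increments of $W$ in $A_j$ and no others. Then
\[
\del_y^l\theta^{A_j}(t,y)=\int_0^\infty\del_s\del_y^lP(s,y)\,\bigl(W^j(t-s)-W^j(t)\bigr)\dd s,
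\]
and $|\del_s\del_y^lP|\ls(\sqrt s+y)^{-4-l}$. At all times this gives
\begin{equation}\label{eq:th1}
y^{1+l}|\del_y^l\theta^{A_j}|\ls b_j\min\bigl((\rho_j/y)^\delta,\rho_j/y\bigr).
\end{equation}
At times at least $\rho_j^2/2$ after $A_j$ it gives
\begin{equation}\label{eq:th2}
y^{1+l}|\del_y^l\theta^{A_j}|\ls b_j\min(y/\rho_j,\rho_j/y).
\end{equation}
By the definition of $m(J)$ and Cauchy-Schwarz, $\sum_{i\le j}b_i\le\eps(j+m(J)+2)$ for all $j$. Summing \eqref{eq:th1} for $j=0$ and \eqref{eq:th2} for $j\ge1$ proves (b).

For (c), use \eqref{eq:th1} for $j\le m+1$ and \eqref{eq:th2} for $j\ge m+2$. This gives the first part of \eqref{eq:adm}. For $j\ge m+2$ we have $b_j\le\sqrt{j+1}$. Hence $\theta'=\theta-\theta^{I_{m+1}}$ is $\ls\sqrt{m+2}/\rho_m$ on the interval. The second part of \eqref{eq:adm} follows from $\Xi(I_{m+1})\le m+2$ and
\[
\gamma_k[\theta]\le\gamma_k[2\theta^{I_{m+1}}]+4\sup_y|\theta'|^2 .\qedhere
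\]
\end{proof}

\section{Local-in-time well-posedness}\label{sec:loc}

Let $Y_T=L^4\bigl((0,T)\times\R_+;H^{3/4}(\R)\bigr)$, where the Sobolev space refers to $x$. A \emph{solution} on $[0,T]$ is a function
\[
v\in C([0,T];H)\cap L^2(0,T;V)\cap Y_T
\]
that satisfies \eqref{eq:v} in distributions.

\begin{prop}\label{prop:loc}
Let $\theta$ be $\Lambda$-admissible on $(0,T)$ and let $v_0\in V$. There is at most one solution. Any solution satisfies \eqref{eq:energy}, lies in $L^4_tC_b$, and has $\langle\del_x\rangle^{2/3}v\in L^\infty_tL^2\cap L^2_tH^1$. A solution exists if
\begin{equation}\label{eq:small}
\Lambda^{12}\|v_0\|_{H^1}^3\|\nabla v_0\|\le c,
\end{equation}
where $c>0$ is absolute.
\end{prop}

\begin{proof}
By Minkowski's inequality and \eqref{eq:interp}, $\|w\|_{Y_T}^2\ls\int\kk\|w_k\|^2_{\mathcal E_k}\dd k$. Since $H^{3/4}(\R)$ is an algebra, Proposition~\ref{prop:mode} gives
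\begin{equation}\label{eq:bil}
\|\cG\mdiv(v\otimes v')\|_{Y_T}\ls\Lambda\|v\|_{Y_T}\|v'\|_{Y_T}.
\end{equation}
Let $w$ be the Stokes flow starting from $v_0$. Then $\|\langle\del_x\rangle\nabla w\|_{L^2L^2}\ls\|\nabla v_0\|$, and hence $\|w\|^4_{Y_T}\ls\|v_0\|^3_{H^1}\|\nabla v_0\|$. By \eqref{eq:K}, $\|\cG Kw\|_{Y_T}\ls\Lambda^2\|\nabla v_0\|$. Every solution satisfies
\[
v=w-\cG Kw-\cG\mdiv(v\otimes v).
\]
Under \eqref{eq:small}, the contraction principle gives a fixed point in $Y_T$. Uniqueness follows from \eqref{eq:bil} on short subintervals.

For any fixed point, Proposition~\ref{prop:mode} gives the stated bound for $\langle\del_x\rangle^{2/3}v$. Then $v\in L^4_tC_b$ by \eqref{eq:interp}. By \eqref{eq:K}, $\del_tv\in L^2V'$, which gives continuity in $H$ and \eqref{eq:energy}.
\end{proof}

Rescaling by a small $h$ preserves $\|v_0\|$, multiplies $\|\nabla v_0\|$ by $h$, and multiplies $\Lambda$ by $h^{-\delta}$. Thus \eqref{eq:small} can always be achieved on a short interval. By Proposition~\ref{prop:noise} and Brownian scaling, $\theta$ is almost surely admissible on every bounded interval when $\sigma$ is small.

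We obtain a unique solution on a maximal interval $[0,\tau^*)$, with $\tau^*>0$. Its existence and its values up to time $t$ depend measurably on $W|_{[0,t]}$. Hence $\tau^*$ is a stopping time and $v$ is adapted. Since $v(s)\in V$ for almost every $s<\tau^*$, the solution can be restarted at almost every time.

\section{Global-in-time well-posedness}\label{sec:glob}

\begin{thm}\label{thm:main}
There is $\sigma_0>0$ such that the following holds for $0<\sigma\le\sigma_0$ and every $v_0\in V$. Almost surely, \eqref{eq:v} has a unique solution on every interval $[0,T]$, $T<\infty$. It is adapted, and for $0<p<1$,
\[
\E\Bigl(\sup_{t\le T}\|v(t)\|^2+\int_0^T\|\nabla v\|^2\dd t\Bigr)^p\le C_p\bigl(\|v_0\|^2+T\|\nabla v_0\|^2\bigr)^p .
\]
\end{thm}

By Brownian scaling it suffices to treat the horizon $1$.

\subsection{Propagation of local smallness}

The following deterministic estimate is the core of the proof. It bounds the local size of $v$, truncated at one, by the earlier state and a \emph{small} multiple of the current dissipation. Let $a$ and $a_0$ be as in Proposition~\ref{prop:Green}(d), and put
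\[
\Pi=\int_0^T\!\!\int\fe\,\varpi,\qquad\Pi_0=\int_0^T\!\!\int\fe\,\varpi_0 .
\]

\begin{prop}\label{prop:key}
There are absolute constants $A$ and $\Lambda_*$ with the following property. Let $\theta$ be $\Lambda$-admissible on $(0,T)$, with $\Lambda\ge\Lambda_*$ and $T\le\Lambda^{-30}$. Let $v$ be a solution on $[0,T]$ with $v_0\in V$. Then for all $\lambda\ge\Lambda$,
\[
\min\Bigl(1,\int_0^T\!\!\int_{D_4}|v|^2\Bigr)\ls\lambda^A\bigl(a_0+q(a)\bigr)+\lambda^{-1/2}\bigl(\Pi_0+q(\Pi)\bigr).
\]
\end{prop}

\begin{proof}
The claim is trivial if $\Pi>\lambda$ or $a>\lambda^{-A/2}$, so assume that neither holds. Put
\[
\ell=\lambda^{400},\qquad n=\lceil\ell^{130}\rceil,\qquad L=16\ell n,\qquad\mu=L^{4\eta}\bigl(\Pi+\sqrt{\Pi_0}\bigr).
\]
Then $L^{4\eta}\le\lambda$ and $\mu\le2\lambda^2$. We write the equation as
\begin{equation}\label{eq:mild}
v=v^0-\cG^\flat\mdiv F,\qquad F=v\otimes v+\theta^\sharp(e_1\otimes v+v\otimes e_1).
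\end{equation}

\emph{Step 1: a retreating barrier.}
Let $b(t,r)=\int_{\Gamma_r}\fe\hat y^\eta$ and $\beta(r)=\int_0^Tb\dd t$. For $\rho\ge1$ we have $\int_0^\rho\beta\ls\Pi_0\rho^{1+2\eta}$. By the weak type inequality for the maximal function, there is a set of $R\in[L/2,L]$ of measure at least $L/4$ on which
\begin{equation}\label{eq:good}
\int_{|r-R|<\rho}\beta\dd r\ls\Pi_0(L+\rho)^{2\eta}\rho\qquad\text{for all }\rho>0 .
\end{equation}
Choose $R_1>\dots>R_n$ in this set with gaps of at least $3\ell$. Let $t_j=jT/n$ and
\[
\mathcal D=\bigcup_j\,(t_{j-1},t_j]\times D_{R_j},\qquad X(t)=\sup_z\|(1_{\mathcal D}v)(\cdot,z)\|_{L^3(0,t)} .
\]
Since $v\in L^4_tC_b$, the function $X$ is continuous and $X(0)=0$.

Fix $t\in(t_{j-1},t_j]$ with $X=X(t)\le1$, and fix $z\in D_R$, where $R=R_j$. We shall bound $|v(z)|_3$. In Steps 2--4, all time norms refer to $(0,t)$. Let $z_0$ be a point of $\Gamma_R$ nearest to $z$. Sums over $\rho$ run through $\ell,2\ell,4\ell,\dots$.

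\emph{Step 2: a first bound for the far field.}
Let $E_\rho=\int_0^t\int_{B_\rho(z_0)}|v|^2$ for $\rho\ge\ell$. The part of $B_\rho(z_0)$ with $y\ge1$ lies in a rectangle in $\{y\ge1\}$ with sides comparable to $\rho$. This rectangle contains a unit square of $D_R$, on which $v$ is controlled by $X$. The Poincar\'e inequality relative to that square has constant $\ls\rho^2\log\rho$. For $y\le1$ we use $|v|^2\le\fe\hat y^\eta$. By \eqref{eq:good},
\begin{equation}\label{eq:E}
E_\rho\ls\rho^2X^2+\Pi_0(L+\rho)^{3\eta}\rho^3 .
\end{equation}
Also $\sum_{\rho\ge L}\rho^{-3}E_\rho\ls\iint|v|^2(1+|z'|)^{-3}\le\Pi$. Hence $\sum_\rho\rho^{-3}E_\rho\ls X+\mu$.

The definition of $F$, Cauchy-Schwarz and \eqref{eq:good} give
\[
\int_{B_\rho(z_0)}|F|_1\ls E_\rho+\Lambda\rho E_\rho^{1/2},\qquad\nu_F(B_\rho(z_0))\ls\Lambda\rho(L+\rho)^{2\eta}\bigl(\Pi_0+\sqrt{\Pi_0}\bigr).
\]
For the part of $\nu_F$ on the wall we used
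\begin{equation}\label{eq:wallpt}
|v(x,y)|^2\ls y^{1-\eta}\int_0^1\fe(x,y')\,y'^\eta\dd y',\qquad y\le1 .
\end{equation}
A dyadic decomposition and \eqref{eq:E} now yield
\begin{equation}\label{eq:N1}
\cN_\ell(z_0)\ls\sum_\rho\rho^{-3}E_\rho+\Lambda\ell^{-1/4}(X+\mu)\ls\Lambda(X+\mu).
\end{equation}

\emph{Step 3: the far field is small.}
The bound \eqref{eq:N1} is not small, but it can be improved by inserting it into the equation. Given $\rho$, let $r=\rho^{9/10}$. For $y'\le2r$ we have $|v|^2\ls r^2\fe\hat y'^\eta$. For $y'\ge2r$, Poincar\'e's inequality controls $v-\phi_r*v$ by $r\nabla v$ in $L^2$. For $z'\in B_\rho(z_0)$ with $y'\ge2r$, Proposition~\ref{prop:Green}(c) and \eqref{eq:mild} give
\[
|\phi_r*(v-v^0)(z')|_3\ls\Lambda^7\cN_r(z')\ls\Lambda^7(\rho/r)^3\cN_\rho(z_0)\ls\Lambda^8\rho^{3/10}(X+\mu).
\]
Therefore
\[
\frac{E_\rho}{\rho^3}\ls\rho^{-1/5}(L+\rho)^{2\eta}\Pi_0+\rho^{-3}\int_{B_{2\rho}(z_0)}|v^0|_2^2+\Lambda^{16}\rho^{-2/5}(X+\mu)^2 .
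\]
Sum over $\rho$ using Proposition~\ref{prop:Green}(d), and return to the first inequality in \eqref{eq:N1}. This gives
\begin{equation}\label{eq:N2}
\cN_\ell(z_0)\ls\Lambda^{16}\bigl(L^3a+\ell^{-1/6}(1+\mu)(X+\mu)\bigr).
\end{equation}
Let $\ell_z=\max(\ell,|z-z_0|/2)$ and $\varphi(z')=\chi(|z'-z|/2\ell_z)$. By Proposition~\ref{prop:Green}(c),
\begin{equation}\label{eq:far}
|\cG^\flat\mdiv((1-\varphi)F)(z)|_3\ls\Lambda^7\cN_\ell(z_0).
\end{equation}

\emph{Step 4: the near field.}
Split $\mdiv(\varphi F)=f^{\rm in}+f^{\rm out}$, where $f^{\rm in}=1_{\mathcal D}\mdiv(\varphi F)$. Before $t_{j-1}$, the support of $\varphi$ lies inside the barrier, because of the gaps between the $R_i$. After $t_{j-1}$, let $F^1,F^2$ be the columns of $\varphi F$, and let $\bar x$ be the point of $[-R,R]$ nearest to $x$. Then
\[
f^{\rm in}=\del_x\bigl[1_{y<R}F^1(\bar x,y)\bigr]+\del_y\bigl[1_{|x|<R}F^2(x,\min(y,R))\bigr].
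\]
So $f^{\rm in}$ is the divergence of a tensor involving only values of $\varphi F$ on $\mathcal D$. By Proposition~\ref{prop:Green}(a),
\begin{equation}\label{eq:in}
|\cG^\flat f^{\rm in}(z)|_3\ls\Lambda^7\bigl(X^2+\Lambda T^{1/3}X\bigr)\le\Lambda^7X^2+\Lambda^{-2}X .
\end{equation}
(One may first truncate the tensor at a large radius. The error at $z$ tends to zero by Lemma~\ref{lem:wall} and \eqref{eq:param}.)

The force $f^{\rm out}$ vanishes unless $\ell_z=\ell$. In that case it is supported in $[t_{j-1},t]\times(B_{2\ell}(z)\setminus D_R)$. For $R<r<R+2\ell$ and a large absolute $C$, put
\[
M(s,r)^2=\ell\,b(s,r)+\int_{B_{C\ell}(z_0)}\bigl(|v|^2+\fe\hat y^\eta\bigr)(s).
\]
The set $\Gamma_r\cap B_{2\ell}(z)$ lies in an arc of $\Gamma_r$ of length $\ls\ell$ that contains a unit segment in $\{y\ge1\}$. Apply the trace theorem on that segment, integrate along the arc, and use \eqref{eq:wallpt} near the wall. This gives $|v|\ls\hat y^{\eta/2}M$ on the arc. Since $|f^{\rm out}|\ls(|v|+\Lambda1_{y\ge1/16})(|\nabla v|+|v|)$, we get
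\[
\|f^{\rm out}(s)\|_{L^2(\Gamma_r)}\ls\ell(M^2+\Lambda M).
\]
By \eqref{eq:E}, $|M(\cdot,r)|_2^2\ls\ell\beta(r)+\ell^3(X^2+L^{3\eta}\Pi_0)$. By \eqref{eq:good},
\[
\int_R^{R+2\ell}(r-R)^{-19/20}\beta(r)\dd r\ls\ell L^{2\eta}\Pi_0 .
\]
Proposition~\ref{prop:Green}(b) thus gives $|\cG^\flat f^{\rm out}(z)|_{7/2}\ls\Lambda^8\ell^6(X+\mu)$. This function vanishes before $t_{j-1}$, and $t-t_{j-1}\le1/n$. By H\"older's inequality,
\begin{equation}\label{eq:out}
|\cG^\flat f^{\rm out}(z)|_3\ls\Lambda^8\ell^6n^{-1/21}(X+\mu)\le\Lambda^8\ell^{-1/6}(X+\mu).
\end{equation}

\emph{Step 5: conclusion.}
For each $z$, the times with $(t,z)\in\mathcal D$ form an initial interval. So \eqref{eq:N2}--\eqref{eq:out} and Proposition~\ref{prop:Green}(d) bound $X$ itself. We have $\ell^{-1/6}\le\lambda^{-66}$. If $\Lambda_*$ is large, then as long as $X\le1$,
\[
X\le\tfrac12X+\lambda^{25}X^2+X_0,\qquad X_0=\lambda^{25}L^3(\sqrt{a_0}+a)+\lambda^{-37}\bigl(\Pi+\sqrt{\Pi_0}\bigr).
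\]
Since $L$ is bounded by a fixed power of $\lambda$, we have $X_0\le\lambda^{-30}$ if $A$ is large. By continuity, $X(T)\le4X_0$. Finally, $\int_0^T\int_{D_4}|v|^2\ls X(T)^2$, while $a^2=q(a)$ and $\Pi^2\le\lambda^{3/2}q(\Pi)$.
\end{proof}

\subsection{Saturation of the energy production}

A \emph{box} over a window $J$ of scale $r$ is a set $Q=(x_Q-r,x_Q+r)\times(r/2,2r)$ with $x_Q\in r\Z$. For $t<\min(\tau^*,1)$ put
\[
d_{J,Q}^2=r^{-2}\int_{J\cap(0,t)}\int_Q|v|^2,\qquad W^*(t)=\sup_{s\le t}|W(s)| .
\]

\begin{lem}\label{lem:prod}
If $\eps$ is a sufficiently small absolute constant, then
\[
\|v(t)\|^2+\int_0^t\|\nabla v\|^2\ls\|v_0\|^2+\int_0^tW^*\|v\|^2+\sum_{J:\,m(J)\ge0}(m(J)+2)^4\sum_Q\min(1,d_{J,Q}^2).
\]
\end{lem}

\begin{proof}
Let $\Phi=-\int_y^\infty\theta$, so that $\del_t\Phi=\del_y^2\Phi=\del_y\theta$. This stream function accumulates contributions from all scales. We first subtract a slowly varying approximation.

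By Proposition~\ref{prop:noise}(b), $|\Phi(r)-\Phi(2^jr)|\le C_2\eps(m+2+j)$ on a window $J$ of scale $r$, where $m=m(J)$. At each time put $c_1=\Phi(1)$. Recursively, let $c_r$ be the point of $[c_{2r}-C_2\eps,c_{2r}+C_2\eps]$ nearest to $\Phi(r)$.

Suppose $\Phi(r)>c_r$, and let $j$ be least with $\Phi(2^jr)\le c_{2^jr}$. Then $c_r=c_{2^jr}+C_2\eps j$, so $\Phi(r)-c_r\le\Phi(r)-\Phi(2^jr)-C_2\eps j$. The other sign is symmetric. Hence on $J$,
\begin{equation}\label{eq:track}
|\Phi(r)-c_r|\ls g,\qquad|\del_tc_r|\le\max_{j\ge0}|\del_y\theta(2^jr)|\ls gr^{-2},\qquad g\coloneqq\eps(m+2).
\end{equation}

Take a smooth dyadic partition $\chi_r(y)$, supported in $(r/2,2r)$, with $\sum_{r\le1}\chi_r=1$ on $(0,1]$. Write
\[
\Phi=\Psi+\sum_{r\le1}\chi_r(\Phi-c_r).
\]
For $y\le1$ we have $\Psi=\sum\chi_rc_r$, so $|\del_y^2\Psi|\ls\eps y^{-2}$. For $y\ge1$ we have $|\del_y^2\Psi|\ls W^*$. By Hardy's inequality, the contribution of $\Psi$ to \eqref{eq:energy} is $\ls\eps\|\nabla v\|^2+W^*\|v\|^2$.

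At each scale, take smooth partitions of unity $\chi_J(s)$ and $\chi_Q(x)$ subordinate to the windows and boxes. Define
\[
Z=\nabla^\perp\bigl(\chi_J\chi_Q\chi_r(\Phi-c_r)\bigr),\qquad P_{J,Q}=\int_0^t\!\!\int v\otimes v:\nabla Z .
\]
The $x$-derivatives of $\chi_Q$ cancel in the sum over $Q$. So the rest of the time integral of the right-hand side of \eqref{eq:energy} is $-\sum_r\sum_{J,Q}P_{J,Q}$. The sum over $r$ converges by dominated convergence: its integrands are bounded by a random multiple of $(1+y^{-2-\delta})|v_1v_2|$, which is integrable by Hardy's inequality and Proposition~\ref{prop:loc}.

By \eqref{eq:track} and Proposition~\ref{prop:noise}(b), $|\nabla^jZ|\ls gr^{-1-j}$ for $j\le2$, and $|\del_tZ|\ls gr^{-3}$. With $d=d_{J,Q}$, we obtain directly
\begin{equation}\label{eq:P1}
|P_{J,Q}|\ls gd^2 .
\end{equation}
But $Z$ is solenoidal, compactly supported and zero at time $0$. Testing \eqref{eq:v} with $Z$ gives
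\[
P_{J,Q}=\langle v(t),Z(t)\rangle-\int_0^t\!\!\int\Bigl(v\cdot(\del_tZ+\Delta Z)+\theta(e_1\otimes v+v\otimes e_1):\nabla Z\Bigr).
\]
With $e_{J,Q}=1_{t\in J}\|v(t)\|_{L^2(Q)}$, it follows that
\begin{equation}\label{eq:P2}
|P_{J,Q}|\ls g\,e_{J,Q}+(g+g^2)d .
\end{equation}
Use \eqref{eq:P1} if $m=-1$ or $d\le1$. Otherwise use \eqref{eq:P2} and Young's inequality. In all cases,
\[
|P_{J,Q}|\ls\eps\bigl(d^2+e_{J,Q}^2\bigr)+1_{m\ge0}(m+2)^4\min(1,d^2).
\]
We have $\sum d_{J,Q}^2\ls\int_0^t\|\nabla v\|^2$ and $\sum e_{J,Q}^2\ls\|v(t)\|^2$. The terms with a factor $\eps$ can therefore be absorbed.
\end{proof}

\subsection{The energy estimate in expectation}

Fix $\eps$ as in Lemma~\ref{lem:prod}. Put $v(s)=v_0$ for $s<0$, and define
\[
\mathsf E(t)=\sup_{s<t}\|v(s)\|^2+\int_0^t\|\nabla v\|^2,\qquad\tau_R=\min\bigl(\tau^*,1,\inf\{t:|W(t)|\ge R\}\bigr).
\]

\begin{prop}\label{prop:apriori}
If $\sigma$ is below an absolute constant, then $\E\,\mathsf E(\tau_R)\ls e^{CR}\|v_0\|_{H^1}^2$ for all $R\ge1$.
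\end{prop}

\begin{proof}
Here $C$ denotes absolute constants. We may assume $C_1\ge\Lambda_*$. Let $t<\min(\tau^*,1)$, and let $J$ be a window of scale $r$ with $m(J)=m\ge0$. Put
\[
h=h(r,m)=\Lambda_m^{16}\rho_{m+2},\qquad\text{so that}\quad h/r\le C^{m+1}.
\]
Rescale by $h$. By Proposition~\ref{prop:noise}(c), $\theta$ becomes $\Lambda$-admissible on $S_m(J)\cup I_m$, with $\Lambda=\Lambda_m^{1+16\delta}$. The length of this interval becomes at most $\Lambda_m^{-32}\le\Lambda^{-30}$.

For almost every $s\in S_m(J)$ with $s<t$, we can thus apply Proposition~\ref{prop:key} on $[\max(s,0),\min(t,t_J)]$, around each $x_0\in h\Z$. We take $\lambda=\lambda_0^{m+1}$, where $\lambda_0\ge C_1^2$ is chosen below. Each box lies in $x_0+D_{4h}$ for its nearest $x_0$, and $O(h/r)$ boxes share the same $x_0$. If $s\ge t$, all $d_{J,Q}$ vanish. Summing over $x_0$ and averaging over $s$ gives
\begin{multline}\label{eq:window}
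(m+2)^4\sum_Q\min(1,d^2_{J,Q})\le(C\lambda_0^A)^{m+1}\int_{S_m(J)}1_{s<t}\,h^{-2}\fs_h\bigl(h^2\fe(s)\bigr)\dd s\\
+(C\lambda_0^{-1/2})^{m+1}\,\fs_h\Bigl(\int_{(S_m(J)\cup I_m)\cap(0,t)}\fe\dd s\Bigr).
\end{multline}

Fix $m$, and partition the time axis by the grid of mesh $4^{m+2}r^2$. These partitions are nested as $r$ varies. Each $S_m(J)\cup I_m$ is covered by two grid intervals, and each grid interval is used by $O(4^m)$ windows. By Lemma~\ref{lem:sum}(b), the last terms in \eqref{eq:window} sum over all $J$ and $m$ to at most
\[
\sum_{m\ge0}(C\lambda_0^{-1/2})^{m+1}\int_0^t\|\nabla v\|^2 .
\]
We fix $\lambda_0$ so large that this is absorbed in Lemma~\ref{lem:prod}. For all $t\le\min(\tau^*,1)$, we arrive at
\begin{multline}\label{eq:path}
\mathsf E(t)\ls\|v_0\|^2+\int_0^tW^*\|v\|^2\\
+\sum_{m\ge0}C^{m+1}\sum_J1_{\Omega_m(J)}\int_{S_m(J)}1_{s<t}\,h^{-2}\fs_h\bigl(h^2\fe(s)\bigr)\dd s .
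\end{multline}

Let $\tau$ be the minimum of $\tau_R$ and the first time at which $\mathsf E$ reaches a given level $N>\|v_0\|^2$. Evaluate \eqref{eq:path} at $t\wedge\tau$. For $s\in S_m(J)$, the integrand is $\mathfrak F_{\max(s,0)}$-measurable. By Proposition~\ref{prop:noise}(a), taking expectations replaces $1_{\Omega_m(J)}$ by at most $\vartheta^{m+1}$.

At each scale, a given $s$ lies in $O(4^m)$ of the intervals $S_m(J)$. All these intervals lie to the right of $-8\cdot4^m$. Summing over the scales by Lemma~\ref{lem:sum}(a), we obtain
\[
\E\,\mathsf E(t\wedge\tau)\ls\|v_0\|^2+R\int_0^t\E\,\mathsf E(s\wedge\tau)\dd s+\sum_{m\ge0}(C\vartheta)^{m+1}\bigl(\|\nabla v_0\|^2+\E\,\mathsf E(t\wedge\tau)\bigr).
\]
For small $\sigma$, the last expectation is absorbed. Apply Gronwall's lemma and let $N\to\infty$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

It remains to show that finite energy excludes blow-up. This is not immediate, because Proposition~\ref{prop:mode} loses a fraction of a derivative. Let
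\[
\mathcal B_R=\{\tau^*<1,\ W^*(1)<R,\ \mathsf E(\tau^*)\le R\}.
\]
By Proposition~\ref{prop:apriori}, these events exhaust $\{\tau^*<1\}$ up to a null set. We show that $\bP(\mathcal B_R)=0$.

Fix a scale $r$. On $\mathcal B_R$, let $J$ be the window of that scale with $t_J-2r^2<\tau^*\le t_J-r^2$, and let $m=\max(m(J),0)$. Then $S_m(J)$ lies before $\tau^*$. For almost every $s\in S_m(J)$, the value $v(s)$, rescaled by $\rho_{m+2}$, violates \eqref{eq:small} with $\Lambda=\Lambda_m$. Otherwise Propositions~\ref{prop:noise}(c) and~\ref{prop:loc} would continue $v$ up to $t_J>\tau^*$. Since $\|v(s)\|^2\le R$, we get $\rho_{m+2}\|\nabla v(s)\|\ge c_R\Lambda_m^{-12}$. Hence
\begin{equation}\label{eq:conc}
\int_{S_m(J)}\|\nabla v\|^2\dd s\ge c_R'\,\Lambda_m^{-24}.
\end{equation}

Fix $m_0$. If $m\le m_0$, then $S_m(J)$ lies within distance $8\cdot4^{m_0}r^2$ of $\tau^*$. On $\mathcal B_R$, the function $\|\nabla v\|^2$ is integrable up to $\tau^*$. So \eqref{eq:conc} implies $\bP(\mathcal B_R,\,m\le m_0)\to0$ as $r\to0$.

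For the remaining case, sum \eqref{eq:conc} over the windows $J'$ of scale $r$ and use independence again:
\begin{align*}
\bP(\mathcal B_R,\,m>m_0)&\le C_R\sum_{i>m_0}\Lambda_i^{24}\sum_{J'}\E\Bigl[1_{\Omega_i(J')}\int_{S_i(J')}1_{s<\tau_R}\|\nabla v\|^2\dd s\Bigr]\\
&\le C'_R\|v_0\|^2_{H^1}\sum_{i>m_0}(C\vartheta)^{i+1}.
\end{align*}
This bound is independent of $r$. For small $\sigma$, it tends to zero as $m_0\to\infty$. Thus $\tau^*\ge1$ almost surely for every $v_0\in V$, and by scaling $\tau^*=\infty$ almost surely.

Finally, decompose according to the events $\{R-1\le W^*(1)<R\}$, $R=1,2,\dots$. H\"older's inequality and Proposition~\ref{prop:apriori} give
\[
\E\,\mathsf E(1)^p\ls\|v_0\|_{H^1}^{2p}\sum_{R\ge1}e^{CR}\,\bP(W^*(1)\ge R-1)^{1-p}.
\]
The series converges because $W^*(1)$ has Gaussian tails. \qed

\section{Smooth approximations and further discussion}\label{sec:further}

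Let $0<\sigma\le\sigma_0$ and $v_0\in V$. Let $\varrho\ge0$ be smooth, supported in $(0,1)$, with integral one, and put $W^n=W*n\varrho(n\,\cdot)$. Let $u^n=\theta^ne_1+v^n$ be the usual solution of \eqref{eq:NS} with the smooth wall velocity $\dot W^n$.

\begin{cor}
Almost surely, $\theta^n\to\theta$ locally uniformly in $y>0$, and $v^n\to v$ in $Y_T$ for every $T<\infty$.
\end{cor}

\begin{proof}
Take $T=1$. The function $\theta^n$ is the time mollification of $\theta$, and both conditions in \eqref{eq:adm} are convex in $\theta$. So the $\theta^n$ are admissible with a common constant. Let $K^n$ and $\cG^n$ be their operators. We look for the solution as $v+w$, where
\[
w+\cG^n\mdiv(v\otimes w+w\otimes v)=\cG^n(K-K^n)v-\cG^n\mdiv(w\otimes w).
\]
Divide $[0,1]$ into finitely many intervals on which $v$ has small $Y$-norm. By \eqref{eq:bil} and causality, the operator on the left has an inverse on $Y_1$ that is bounded uniformly in $n$. The proof of \eqref{eq:K}, the regularity in Proposition~\ref{prop:loc} and dominated convergence give $\cG^n(K-K^n)v\to0$ in $Y_1$. For large $n$, the contraction principle gives a solution $w$, which tends to zero. By the classical uniqueness theorem in two dimensions, $v+w=v^n$.
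\end{proof}

The wall may also have a mean motion of any size.

\begin{cor}
Let $b$ be progressively measurable with $\int_0^Tb^2\dd t<\infty$ almost surely. Then \eqref{eq:NS} with wall velocity $b+\sigma\dot B$ has almost surely a unique solution on $[0,T]$.
\end{cor}

\begin{proof}
Unique solvability is a property of the path $W$. The law of $\int_0^\cdot b+\sigma B$ is absolutely continuous with respect to that of $\sigma B$; see \cite[Ch.~7]{LS}.
\end{proof}

We do not know whether the restriction $\sigma\le\sigma_0$ can be removed. It is already used in the linear theory, in Lemma~\ref{lem:conc}. We have also used the flat geometry and the independence of $\theta$ from $x$ in Section~\ref{sec:op}. Global well-posedness for white noise that varies along the wall, or in a bounded domain, is not covered by our proof.

\end{document}
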